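# Leopoldt's conjecture and 3-class groups for almost all totally real cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We order the totally real cubic fields $F$ by the product of their ramified primes, and prove that 100% of them satisfy Leopoldt's conjecture at $3$. In the same ordering we show that $3\,\mathrm{Cl}_F[3^\infty]$ has the Cohen–Lenstra distribution for unit rank $2$. Both results are unconditional. They follow from an equidistribution theorem for pairings attached to cubic characters of a varying real quadratic field.

## 1. Introduction

### 1.1. Leopoldt's conjecture

In [Br] Brumer, completing work of Ax, proved Leopoldt's conjecture for abelian extensions of $\mathbb Q$ and of imaginary quadratic fields. The fields of smallest degree for which it remains open are the totally real non-Galois cubic fields. For these, the conjecture at $p$ says that the field has only one $\mathbb Z_p$-extension. Transcendence theory bounds the defect by $1$ [Wa]. Ferri and Johnston [FJ], using methods of Buchmann and Sands, proved the conjecture at any given finite set of primes for an infinite family of cubic fields with explicit units. We prove it at $3$ for almost all totally real cubic fields.

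Let $\mathcal F(X)$ be the set of isomorphism classes of totally real cubic fields in which the product of the ramified primes is at most $X$. See [Wo1, BL] for the merits of this ordering. Shankar and Thorne [ST, Theorem 2] showed that
$$\#\mathcal F(X)\sim c_0X\log X,\qquad c_0>0. \tag{1.1}$$

**Theorem 1.1.** *The proportion of $F\in\mathcal F(X)$ that satisfy Leopoldt's conjecture at $3$ tends to $1$ as $X\to\infty$.*

### 1.2. Class groups at the prime 3

The Cohen–Lenstra–Martinet heuristics [CL, CM] do not cover the $3$-part of the class group of a cubic field, whose rank grows with the number of totally ramified primes. For the analogous problem for quadratic fields, Gerth [Ge] proposed multiplying the class group by the bad prime. Smith [Sm] proved Gerth's conjecture, together with extensions of it to cyclic extensions of prime degree of a fixed base field; see also [KP1]. We obtain the corresponding law for cubic fields.

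**Theorem 1.2.** *For every finite abelian $3$-group $A$ one has*
$$\lim_{X\to\infty}\frac{\#\{F\in\mathcal F(X):3\,\mathrm{Cl}_F[3^\infty]\cong A\}}{\#\mathcal F(X)}=\frac{\prod_{i\ge3}(1-3^{-i})}{(\#A)^2\cdot\#\mathrm{Aut}\,A}.$$

**Remarks.**

1. The $3$-class group is therefore elementary abelian for about $94.5\%$ of the fields.
2. By [FJ], Theorem 1.1 gives Leopoldt's conjecture at $3$ for the Galois closures of the same fields.
3. Our proofs need many totally ramified primes. They do not apply to the ordering by discriminant, or to primes other than $3$.

### 1.3. The method

A non-Galois cubic field corresponds to a cubic character of a ray class group of its quadratic resolvent. Following Smith [Sm], we attach a sequence of pairings to this character, and study them as a few ramified primes vary in a grid. The quadratic field cannot be kept fixed here, since its discriminant is typically a power of $X$. Moreover, the kernels of the first pairing have unbounded dimension.

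We compute the pairings from Koch's presentations [Ko] in terms of Milnor invariants, in the spirit of Morishita [Mo]. The truncated Magnus algebra and the cyclic symmetry in Section 4 go back to Milnor [Mi]; a related reciprocity law is in [KP2]. Gowers's box norm [Go] then reduces the problem to the Chebotarev theorem in extensions of bounded degree. That theorem is available for almost all quadratic resolvents, with an error term small enough to absorb the growing dimensions.

### 1.4. Notation

Only $O(X)$ fields in $\mathcal F(X)$ are cyclic, and we discard them. We use the following notation throughout.

| Symbol | Meaning |
|---|---|
| $L$, $k$, $d$ | the Galois closure of $F$, its quadratic subfield, the discriminant of $k$ |
| $f$ | the product of the primes $p\ne3$ that are totally ramified in $F$ |
| $K$, $\Delta$ | $k(\mu_3)$ and $\mathrm{Gal}(K/\mathbb Q)$ |
| $\eta$, $\omega$ | the characters of $\Delta$ cutting out $k$ and $\mathbb Q(\mu_3)$ |
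| $\iota$, $\sigma$ | complex conjugation, and the element with $\eta(\sigma)=\omega(\sigma)=-1$ |
| $\nu(n)$ | the number of prime factors of $n$ |
| $e(a)$ | $\exp(2\pi ia/3)$, for $a\in\mathbb F_3$ |

A prime $p\mid f$ is unramified in $K$, with Frobenius $1$ or $\sigma$. We call primes with these Frobenius elements *split* and *inert*, respectively.

A *character of $K$* is a continuous homomorphism $\mathrm{Gal}(\bar K/K)\to\mathbb F_3$. It has *type* $\theta$ if $\Delta$ acts on it through $\theta$. It is *trivial at $p$* if it vanishes on all decomposition groups above $p$.

Fix an integer $M\ge3$, on which implied constants may depend. The letter $c$ denotes positive constants. Put $\xi=(\log X)^{10^{-6}}$. A prime is *large* if it exceeds $\exp(\xi^5)$, and *small* otherwise. We partition $(\exp(\xi^5),\infty)$ into *short intervals*, whose end points have ratio $1+(\log X)^{-4}$.

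## 2. Typical fields

In this section we isolate the properties of $F$ that the later arguments need, and show that almost all fields have them.

### 2.1. The Chebotarev theorem on average

Fix $D$, sufficiently large in terms of $M$. We consider non-trivial irreducible Artin representations $\rho$ over $\mathbb Q$ whose image has order at most $D$ and has a normal Sylow $3$-subgroup with quotient of exponent at most $2$. Let $q(\rho)$ be the product of the ramified primes. Call such a $\rho$ *exceptional* if
$$\Big|\sum_{p\le t,\ p\nmid q(\rho)}\mathrm{tr}\,\rho(\mathrm{Frob}_p)\Big|>te^{-\xi}\quad\text{for some }t\in[\exp(\xi^5),X^2].$$
The following is a large sieve argument of the kind used in [DK]. See [LS] for far more general results.

**Lemma 2.1.** *For $\exp(\xi^3)\le Q\le X^D$, at most $Q^{O(1/\xi^2)}$ exceptional $\rho$ have $q(\rho)\le Q$.*

*Proof.* Let $a_\rho$ be completely multiplicative, with $a_\rho(p)=\mathrm{tr}\,\rho(\mathrm{Frob}_p)$ for unramified $p>D^4$, and $a_\rho(p)=0$ otherwise.

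The groups in question are supersolvable, hence monomial. For $\rho\not\cong\rho'$, the function $L(s,\rho\otimes\bar\rho')$ is therefore a product of entire Hecke $L$-functions of bounded degree and conductor $Q^{O(1)}$. Shifting a contour to $\mathrm{Re}\,s=3/4$ and using the convexity bound gives
$$\sum_n a_\rho(n)\overline{a_{\rho'}(n)}e^{-n/N}\ll Q^BN^{3/4}$$
for a constant $B$. For $\rho=\rho'$ the sum is trivially $O(N(\log N)^D)$.

Round $t$ to a power of $1+e^{-2\xi}$. We find one $t$ for which a proportion at least $e^{-3\xi}$ of the exceptional $\rho$, say $R$ of them, satisfy $|\sum_{p\le t}a_\rho(p)|\ge te^{-\xi}/2$. Let $g$ be least with $N=t^g\ge Q^{8B}$.

The $g$-th power of the sum over primes is $\sum_{n\le N}b(n)a_\rho(n)$, where $b$ is independent of $\rho$ and $\sum b(n)^2\le g!N$. Summing over $\rho$ with suitable phases and applying Cauchy–Schwarz gives
$$R^2N^2(2e^{\xi})^{-2g}\ll g!N\big(RN(\log N)^D+R^2N^{7/8}\big).$$
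Since $g\ll\log X$ and $\log N\gg g\xi^5$, the last term is negligible, and $R\ll e^{3g\xi}$. Finally, $g\xi\ll\xi+\xi^{-4}\log Q\ll\xi^{-2}\log Q$. ∎

Call $d$ *good* if no exceptional $\rho$ with $q(\rho)\le X^D$ cuts out a field containing $\sqrt d$ or $\sqrt{-3d}$. At most $X^{O(1/\xi^2)}$ values of $d$ are not good.

### 2.2. Almost all fields are typical

**Definition 2.2.** The field $F$ is *typical* if the following hold.

- **(T1)** $d$ is good, $\nu(f)\le\xi^{1/4}$, and no short interval contains two prime factors of $f$.
- **(T2)** $f$ has at least $M$ large inert prime factors.
- **(T3)** Every non-zero character of $K$ unramified outside $3f$ is non-trivial at more than $M$ large primes dividing $f$.
- **(T4)** Every such character of type $1$ or $\eta\omega$ is unramified and non-trivial at some large prime dividing $f$.

**Proposition 2.3.** *All but $o(X\log X)$ fields in $\mathcal F(2X)$ are typical.*

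*Proof.* We have $f\le H$, where $H=8X/d$. We use three known facts.

First, put $h(d)=\#\mathrm{Cl}_k[3]$. By [DH] we have $\sum_{d\le t}h(d)\ll t$, so $\sum_dh(d)H\ll X\log X$. By class field theory and Scholz reflection, $K$ has $O(h(d)3^{\nu(f)})$ characters of each type that are unramified outside $3f$.

Second, by [CT, Theorem 2.5], for squarefree $f>1$ prime to $3d$ the number of fields with invariants $(d,f)$ is
$$n(d,f)=c_d\,w(f)+\sum_Ec_E\prod_{p\mid f}\mathrm{tr}\,\rho_E(\mathrm{Frob}_p),\qquad w(f)=\prod_{p\mid f}(1+\eta\omega(p)). \tag{2.1}$$
Here $E$ runs over $O(h(d))$ cubic fields of discriminant $-d/3$, $-3d$ or $-27d$, and $\rho_E$ is the associated two-dimensional representation. The coefficients are bounded and independent of $f$. In particular $n(d,f)\ll h(d)w(f)$, and this also holds for $f=1$.

Third, let $g\ge0$ be multiplicative, supported on squarefree integers and bounded on primes. Then [HT, Theorem 01] gives
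$$\sum_{n\le t}g(n)\ll\frac t{\log 2t}\exp\Big(\sum_{p\le t}\frac{g(p)}p\Big). \tag{2.2}$$

*Step 1: the range of $d$.* For $d\le X^{1/\xi}$, Perron's formula and the convexity bound applied to (2.1) give
$$\sum_{f\le H}n(d,f)\ll L(1,\eta\omega)H+H^{1-c}.$$
The values $L(1,\eta\omega)$ are bounded on average over $d$, so these $d$ contribute $O(\xi^{-1}X\log X)$.

Any $d$ contributes $O(h(d)H\log 2H)$. Hence those with $\log H<(\log X)^{1/3}$ contribute $O(X(\log X)^{2/3})$. Since $h(d)\ll d^{2/3}$, the $d>X^{1/\xi}$ that are not good contribute $o(X)$.

So assume that $d$ is good and $\log H\ge(\log X)^{1/3}$. Say that a set of large primes has *density* $\kappa$ if its sum of reciprocals up to $t$ is $\kappa\log(\xi^{-5}\log t)+O(1)$ for $\exp(\xi^5)\le t\le X^2$. The split primes and the inert primes each have density $1/4$.

*Step 2: the size of $h(d)$.* By (2.2), the $f$ without large prime factors contribute $O(h(d)H\xi^{10}/\log H)$, which is negligible.

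Sum (2.1) over the other $f$. The first term gives $O(H\xi^5)$, by (2.2). Each $E$ gives $O(He^{-\xi}\log^2X)$, as one sees by summing first over the largest prime factor of $f$, since $\rho_E$ is not exceptional. Thus the $d$ with $h(d)>\xi^6$ contribute $O(\xi^{-1}X\log X)$.

We may now assume that $h(d)\le\xi^6$. It suffices to show that the $f\le H$ violating one of (T1)–(T4) have total $w$-weight $o(H\xi^{-6})$.

*Step 3: the prime factors of $f$.* The $f$ violating (T1) have weight
$$\ll 2^{-\xi^{1/4}}H\log^3X+H(\log X)^{-2}.$$
Let $\nu_s$ and $\nu_i$ count the large split and the large inert prime factors of $f$. Applying (2.2) to $w\,2^{-\nu_i}$ bounds the weight of the $f$ violating (T2) by $O(H\xi^{10}(\log H)^{-1/4})$. Applying it to $w\,e^{(\nu_s-\nu_i)/20}$ shows that
$$\nu_s-\nu_i\le\tfrac1{20}\log\log H \tag{2.3}$$
outside a set of weight $O(H\xi^{10}(\log H)^{-1/1000})$.

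*Step 4: characters.* If (T3) fails, then it fails for a character $b$ that has a type. Such a $b$ cuts out a Galois extension of $\mathbb Q$ with group $\mathbb Z/3\rtimes\Delta$.

Since $d$ is good, an exceptional representation $\rho$ of this group has $q(\rho)\mid3f$, and its $L$-function belongs to a non-real Hecke character of $\mathbb Q$ or $\mathbb Q(\mu_3)$. The prime number theorem for these characters [IK, Theorems 5.13 and 5.35] forces $q(\rho)>\exp(\xi^3)$. By Lemma 2.1, the $f$ for which $3f$ has such a divisor have weight $O(H\log X\exp(-\xi^3/2))$.

We may therefore restrict to $b$ with no exceptional representation. The split primes at which $b$ is trivial then have density $1/12$. If $b$ has type $1$ or $\eta\omega$, the same holds for the inert primes. In that case $b$ is also unramified at inert primes, because $\sigma$ inverts their inertia.

Write $f=f_1f_2$, where $f_2$ is the product of the large prime factors at which $b$ is trivial. We sum over $f_1$, then over $b$ unramified outside $3f_1$, and then over $f_2$. Suppose that the resulting multiplicative weights on $f_1$ and $f_2$ have means $\kappa_1,\kappa_2>0$ on large primes. Small primes have weight at most $6$, so (2.2) and dyadic summation bound the total by
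$$O\big(\xi^{36}H(\log H)^{\kappa_1+\kappa_2-1}\big).$$

If $b$ violates (T3), then $f_1$ has at most $M$ large prime factors. We may insert a factor $1/60$ for each, at the cost of $60^M$. This gives $\kappa_1=1/20$ and $\kappa_2=2/3$, which suffices.

If $b$ violates (T4), then each large prime of $f_1$ is split, and there are two possibilities for the restriction of $b$ to its inertia. By (2.3) we may insert $3^{\nu_i-\nu_s}$ at the cost of $(\log H)^{(\log3)/20}$. This gives $\kappa_1=1/3$ and $\kappa_2=5/9$. Since $8/9+(\log3)/20<1$, the proof is complete. ∎

Let $\mathcal T(X)$ be the set of typical fields for which the product of the ramified primes becomes at most $X$ when each large prime factor of $f$ is replaced by the lower end of its short interval. By (1.1) and Proposition 2.3, the sets $\mathcal T(X)$ and $\mathcal F(X)$ differ in $o(X\log X)$ elements.

## 3. Cocycles and pairings

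In this section we express both main theorems in terms of a sequence of pairings.

### 3.1. Presentations

Let $k'\in\{k,K\}$, and let $n$ be a product of distinct split and inert primes. Let $G_n(k')$ be the Galois group of the maximal pro-$3$ extension of $k'$ unramified outside $3n$. For a prime $w$ of $k'$, let $D_w$ be the maximal pro-$3$ Galois group of $k'_w$, with inertia subgroup $I_w$. A bar over a group denotes its Frattini quotient.

A minimal presentation $\Phi_w\to D_w$ has one relator $r_w$ if $\mu_3\subset k'_w$, and none otherwise. For $w\mid n$ we may take $r_w=y\tau y^{-1}\tau^{-\mathrm Nw}$, with $y$ a Frobenius element and $\tau$ a generator of inertia.

Class field theory identifies $\bar D_w$ with $k_w'^{\times}/k_w'^{\times3}$. The kernel of
$$\bigoplus_{w\mid3n}\bar D_w\to\bar G_n(k') \tag{3.1}$$
consists of the localisations of those $b\in k'^\times/k'^{\times3}$ whose valuations outside $3n$ are divisible by $3$. Kummer theory embeds this group of $b$ in the characters of $K$ unramified outside $3n$.

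Call $n$ *sufficient* if no non-zero character of $K$ unramified outside $3n$ is trivial at all $p\mid n$. Multiples of a sufficient $n$ are sufficient. If $F$ is typical, then by (T3) $f$ remains sufficient after any $M$ primes are removed.

**Lemma 3.1.** *Let $n$ be sufficient.*

1. *The dimension of $\bar G_n(k')$ is $\#\{w\mid3n:\mu_3\subset k'_w\}$, plus $1$ if $k'=k$, and plus $2$ if $k'=K$.*
2. *In a minimal presentation $\Phi\to G_n(k')$, for any lifts $\Phi_w\to\Phi$ of the local maps, the $r_w$ with $w\mid3n$ normally generate the kernel.*
3. *The map $\bigoplus_{w\mid3}\bar D_w\to\bar G_n(k')$ is injective.*

*Proof.* Parts 1 and 2 are the theorems of Shafarevich and Koch [Ko, Chapter 11], [NSW, §10.7]. They apply because the obstruction group, dual to the group of $b$ that are locally trivial at all $w\mid 3n$, vanishes. Part 3 follows from the description of the kernel of (3.1). ∎

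### 3.2. The pairings

Let $F$ be typical, put $G=G_f(k)$, and let $\chi\colon G\to\mathbb F_3$ cut out $L$. It is determined up to sign and satisfies $\sigma\chi=-\chi$.

Let $\mathcal O=\mathbb Z_3[\zeta]$, with $\zeta$ of order $3$, and put $\lambda=\zeta^{-1}-\zeta$. Then $\zeta-1\equiv\lambda\pmod{\lambda^2}$. Let $G$ act on $\mathcal O$ by $\zeta^\chi$.

We treat two problems at once, labelled $u=0$ and $u=2$. A cocycle $G\to\mathcal O/\lambda^n$ is *admissible* if, for every $w\mid3$, its restriction to $D_w$

- lifts to a cocycle $D_w\to\mathcal O$, when $u=0$;
- vanishes on $I_w\cap\ker\chi$, when $u=2$.

Let $W$ consist of the primes of $k$ above $f$ and, when $u=2$, the primes above $3$ that ramify in $L$. For $w\in W$ choose a Frobenius element $g_w\in\ker\chi$, and $\tau_w\in I_w$ with $\chi(\tau_w)\ne0$. Every cocycle satisfies
$$z(\tau_w^3)=0,\qquad z(g_w\tau_wg_w^{-1})=z(\tau_w)+(1-\zeta^{\chi(\tau_w)})z(g_w). \tag{3.2}$$
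An admissible cocycle $\tilde z$ modulo $\lambda^{j+1}$ therefore has $\lambda\tilde z(g_w)=0$. It defines a vector
$$\partial_j\tilde z=(\tilde z(g_w)/\lambda^j)_w\in\mathbb F_3^W,$$
which does not depend on the choice of the $g_w$.

For $j\ge0$, let $Z_j$ be the space of $z\in\mathrm{Hom}(G,\mathbb F_3)$ that lift to an admissible cocycle $\tilde z$ modulo $\lambda^{j+1}$, taken modulo $\chi$. Note that $\chi$ itself lifts to $(\zeta^\chi-1)/\lambda$. Put $V_0=\mathbb F_3^W$, and let $V_{j+1}$ be the orthogonal complement of the image of $\partial_j$. Define
$$B_j\colon Z_j\times V_j\to\mathbb F_3,\qquad B_j(z,v)=v\cdot\partial_j\tilde z.$$

**Lemma 3.2.** *Let $\Phi\to G$ be a minimal presentation whose generators include those of $\Phi_w$ for all $w\mid3$, and lift $g_w,\tau_w$ to $\Phi_w$. The module of cocycles $\Phi\to\mathcal O$ has a direct summand $\Lambda$ of rank $\#W+1-u$, defined by conditions above $3$ alone, with the following property. If*
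$$N\colon\Lambda\to\mathcal O^W,\qquad z\mapsto(z(g_w))_w,$$
*then the admissible cocycles modulo $\lambda^{j+1}$ are the reductions of the $z\in\Lambda$ with $Nz\equiv0\pmod{\lambda^j}$.*

*Consequently $B_j$ is well defined, its kernels are $Z_{j+1}$ and $V_{j+1}$, and $\dim V_j=\dim Z_j+u$. The spaces $Z_j$ and $V_j$ depend only on $N$ modulo $\lambda^j$.*

*Proof.* A cocycle on $\Phi$ may be prescribed freely on the generators.

For $u=0$, let $\Lambda$ consist of the cocycles that factor through $D_w$ on each $\Phi_w$ with $w\mid3$. Local duality gives $H^2(k_w,\mathcal O\otimes\mathbb Q)=0$, so each relator $r_w$ imposes one non-trivial condition.

For $u=2$, choose a basis of $\Phi_w$ consisting of a Frobenius element (namely $g_w$, if $w\in W$), of $\tau_w$ if $w\in W$, and of elements mapping to $I_w\cap\ker\chi$. Let $\Lambda$ consist of the cocycles vanishing on these last elements.

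In both cases the rank follows from Lemma 3.1(1). Indeed, $\Phi_w$ has $[k_w:\mathbb Q_3]+1$ generators, and one more if $\mu_3\subset k_w$.

By Lemma 3.1(2), a cocycle descends to $G$ if and only if it descends to every $D_w$. The description of the admissible cocycles now follows from (3.2). The remaining claims are read off from the Smith normal form of $N$. ∎

Lift $\sigma$ to an involution of the extension defining $G$, and let it act on $\mathcal O$ by conjugation. It then acts on admissible cocycles, and it permutes $W$. Since $\sigma\lambda=-\lambda$, we have
$$B_j(\sigma z,\sigma v)=(-1)^jB_j(z,v). \tag{3.3}$$

**Lemma 3.3.**

1. *The involution $\sigma$ acts by $-1$ on $Z_1$ and by $1$ on $V_1$. Hence $B_j=0$ for even $j\ge2$.*
2. *For $z$ representing an element of $Z_1$, for $v\in V_1$ and for $p\mid f$, there are $z_p,v_p\in\mathbb F_3$ with $z|_{D_w}=z_p\chi|_{D_w}$ and $v_w=v_p$ for all $w\mid p$. If $v\neq0$, then $v_p\ne0$ for some large $p$. If $z\notin\mathbb F_3\chi$, then $z_p$ is non-constant on the large primes, even after any one of them is removed.*
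3. *One has $\dim Z_1\ge M-3$.*

*Proof.* If $z$ represents an element of $Z_1$, then $z(g_w)=0$. So $z$ is a multiple of $\chi$ on $D_w$ for $w\mid f$, and is trivial or ramified there. The same holds for its $\sigma$-invariant part, which vanishes by (T4).

If $v\in V_1$, then $\sum v_wg_w$ is killed by all admissible homomorphisms. After adding elements of the $\bar D_w$, $w\mid3$, that are orthogonal to the local conditions, it lies in the kernel of (3.1). It thus comes from some $b\in k^\times/k^{\times3}$.

The local conditions allow unramified homomorphisms, so $b\ne0$ if $v\ne0$. At $w\mid f$, the Kummer character of $b$ is trivial if $v_w=0$, and ramified otherwise. If $\sigma v=-v$, we may take this character to have type $\eta\omega$, and (T4) gives $v=0$. Together with (3.3), this proves part 1.

Part 2 follows by applying (T3) to $b$ and to the characters $z-a\chi$, $a\in\mathbb F_3$.

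For part 3, the invariants of $V_0$ have dimension at least $\nu(f)$. The invariants of $Z_0$ come from cubic Dirichlet characters, so their dimension is at most one more than the number of split primes dividing $f$. By (3.3) and (T2), $\dim V_1\ge M-1$. ∎

**Lemma 3.4.** *For $u=0$, if Leopoldt's conjecture at $3$ fails for $F$, then $Z_j\ne0$ for all $j$. For $u=2$ and $n\ge1$, the $3$-rank of $3^n\mathrm{Cl}_F$ is $\dim Z_{2n+1}$.*

*Proof.* If $F$ has a non-cyclotomic $\mathbb Z_3$-extension, then $\mathrm{Hom}(\mathrm{Gal}(\bar L/L),\mathbb Q_3)$ contains the two-dimensional representation of $\mathrm{Gal}(L/\mathbb Q)$. These homomorphisms are unramified outside $3$, so inflation–restriction gives $H^1(G,\mathcal O\otimes\mathbb Q)\ne0$. Hence $\ker N$ has rank at least $2$, which proves the first claim.

Let $u=2$. Let $\gamma$ generate $\mathrm{Gal}(L/k)$, and put $C=\mathrm{Cl}_L[3^\infty]$. The subgroup $(1+\gamma+\gamma^2)C$ comes from $k$, so $\sigma$ acts on it by $-1$. Thus $\mathrm{Cl}_F[3^\infty]$ is the group of $\sigma$-invariants of $C'=C/(1+\gamma+\gamma^2)C$.

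Let $S$ be the group of classes of admissible cocycles with values in $T=(\mathcal O\otimes\mathbb Q)/\mathcal O$. These are the cocycles on the Galois group over $k$ of the Hilbert $3$-class field of $L$. That group is $C\rtimes\langle\gamma\rangle$, because $L/k$ is ramified. Since $H^1(\langle\gamma\rangle,T)=0$, we get $S=\mathrm{Hom}_{\mathcal O}(C',T)$. So $\mathrm{Cl}_F[3^\infty]$ is dual to one of the two $\sigma$-eigenspaces of $S$.

By definition $Z_j=(\lambda^jS)[\lambda]$, so there is an exact sequence
$$0\to Z_{2n}\to(3^nS)[3]\xrightarrow{\ \lambda\ }Z_{2n+1}\to0.$$
By Lemma 3.3 we have $Z_{2n}=Z_{2n+1}$, and $\sigma$ acts on this space by a scalar. As $\lambda$ anticommutes with $\sigma$, both eigenspaces of the middle term have dimension $\dim Z_{2n+1}$. ∎

## 4. Varying the ramified primes

This section proves that the pairings of odd index are equidistributed. Fix $u$ and an odd $j\ge1$, and put $m=j+2$. Assume that $m\le M$, and write $[m]=\{1,\dots,m\}$.

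**Proposition 4.1.** *Let $\mathrm{wt}(F,\phi)$ be bounded by $1$, and depend only on $\dim Z_1,\dots,\dim Z_j$ and on the rank of the tensor $\phi$. Then*
$$\sum_{F\in\mathcal T(X)}\ \sum_{0\ne\phi\in Z_j\otimes V_j}\mathrm{wt}(F,\phi)\,e(B_j(\phi))\ll Xe^{-c\xi}.$$

We sum over both choices of $\chi$ for each $F$.

### 4.1. Frames

Write $\phi=\sum_lz_l\otimes v_l$. For a tuple $x=(P_1,\dots,P_m)$ of distinct large prime factors of $f$, put
$$\phi_{i',i}=\sum_l(z_l)_{P_{i'}}(v_l)_{P_i}.$$
By Lemma 3.3(2) we can choose $P_m$ with $\sum_l(v_l)_{P_m}z_l\ne0$ in $Z_j$, and then complete it to a tuple with
$$\phi_{m-1,m}\ne\phi_{m-2,m}. \tag{4.1}$$
Assign to $(F,\phi)$ the lexicographically least tuple satisfying (4.1).

The *frame* of $(F,\phi)$ consists of $d$, of $f_0=f/(P_1\cdots P_m)$, and, for each $i$, of the short interval containing $P_i$ and its Frobenius $s_i\in\{1,\sigma\}$. Let $U_i$ be the integer part of the upper end of that interval.

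Since $df_0\prod U_i\ll X$, the sum of $\prod U_i$ over all frames is at most $X(\log X)^{O(1)}$. It therefore suffices to bound the contribution of one frame by $O(e^{-c\xi}\prod U_i)$.

Fix a frame that occurs. Let $\mathcal P_i$ be the set of primes in the $i$-th interval with Frobenius $s_i$, and let $\mathcal P$ be the union of these disjoint sets. The number $f_0$ is sufficient. Put $n=f_0\prod_{P\in\mathcal P}P$ and $\hat G=G_n(K)$. The corresponding Galois group over $\mathbb Q$ is $\hat G\rtimes\Delta$.

For $P\in\mathcal P_i$, Sylow's theorem lets us choose a place above $P$ and a Frobenius element whose $2$-part is $s_i$. Let $y_P\in\hat G$ be that element if $s_i=1$, and its square if $s_i=\sigma$. Let $\tau_P$ generate inertia at this place. If $s_i=\sigma$, then $\sigma$ fixes $y_P$ and inverts $\tau_P$.

Fix an isomorphism $\mathbb F_3\cong\mu_3(K)$. Inverting $\tau_P$ if necessary, we arrange that the local relator pairs to $1$ with the local class of invariant $1/3$.

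Put $\Delta_i=\Delta$ if $s_i=1$, and $\Delta_i=\{1,\iota\}$ otherwise. For $\delta\in\Delta_i$, let $\tau_{P,\delta}$ and $y_{P,\delta}$ be the conjugates of $\tau_P$ and $y_P$ by $\delta$. They belong to the different primes of $K$ above $P$.

By Lemma 3.1, the $\tau_{P,\delta}$ extend to a minimal generating set of $\hat G$ by adding *base generators* of two kinds.

- Those of the first kind complete the images of the $\tau_{P,\delta}$ to a minimal generating set of $G_n(k)$, which includes generators of the local groups above $3$.
- Those of the second kind map to $1$ in $G_n(k)$.

Let $\Phi$ be the free pro-$3$ group on all these generators, and lift each $y_{P,\delta}$ to $\Phi$. Let $\mathcal B\subset\Phi$ consist of lifts of the local generators at the primes of $K$ above $3f_0$, and of lifts of the $\Delta$-conjugates of the base generators.

Now let $x\in\prod\mathcal P_i$. Kill the base generators of the second kind and the $\tau_{P,\delta}$ with $P$ not in $x$, and identify $\tau_{P,\delta}$ with $\tau_{P,\iota\delta}$. This gives a presentation of $G_{f_0P_1\cdots P_m}(k)$ as in Lemma 3.2.

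We label the generators and primes above $P_i$ by $(i,\delta)$, and say that they have *index* $i$. Then $\chi$ and $\phi$ have coordinates in spaces that do not depend on $x$. By (T1) there are $\exp(O(\xi^{1/2}))$ choices for these coordinates, and we fix one. The module $\Lambda$ is now fixed, and only the matrix $N=N_x$ varies.

### 4.2. The leading term

Let $\mathbb A$ be the free associative $\mathbb F_3$-algebra on letters $a_{i,\delta}$, for $i\in[m]$ and $\delta\in\Delta_i$, modulo all words containing two letters of the same index $i$. Then $\mathbb A=\bigoplus_{I\subset[m]}\mathbb A_I$, where $\mathbb A_I$ is spanned by the words with set of indices $I$. The group $\Delta$ acts on the letters by translation, with $\sigma a_{i,\delta}=-a_{i,\delta}$ when $s_i=\sigma$.

For $\kappa\colon\mathcal P\to\mathbb F_3$, define $\mu_\kappa\colon\Phi\to\mathbb A^\times$ by sending the base generators to $1$ and
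$$\tau_{P,\delta}\mapsto1+\kappa(P)a_{i,\delta}\qquad(P\in\mathcal P_i).$$
The component $\mu_\kappa(g)_I$ is multilinear in the restrictions $\kappa|_{\mathcal P_i}$ with $i\in I$, and independent of the others. We write $\mu_x$ when $\kappa$ is the indicator function of $x$.

For a cocycle $z$ on a free group, Fox calculus gives
$$z(g)=\sum_h\frac{\partial g}{\partial h}\,z(h),$$
where $h$ runs over the generators. To obtain $\partial g/\partial h$, take the words ending in $t_h$ in the Magnus expansion of $g$, delete that last letter, and substitute $t_{h'}=\zeta^{\chi(h')}-1$ for every $h'$.

In the presentation attached to $x$, write $\partial g/\partial h=\sum_I(\partial g/\partial h)_I$, sorting the remaining words by the set $I$ of indices that occur in them. The term $(\partial g/\partial h)_I$ is divisible by $\lambda^{\#I}$. It depends only on the coordinates of $x$ in $I$ and at the indices of $g$ and $h$.

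Let $g$ run over $\mathcal B$ and the $y_{P_i,\delta}$, where the latter have index $i$. The *colour* of $x$ is the following list.

- **(C1)** The $\mu_x(g)_I$ for which $I$ and the index of $g$ do not cover $[m]$.
- **(C2)** The exponent sums modulo $3$ of $g$ in the base generators and in the $\tau_{P_i,\delta}$.
- **(C3)** The $(\partial g/\partial h)_I$ modulo $\lambda^{j+1}$ for which $I$ and the indices of $g$ and $h$ do not cover $[m]$.

Since $m\ge3$, each entry is independent of at least one coordinate of $x$. There are $\exp(O(\xi^{1/2}))$ colours.

Put $\chi_i=\chi(\tau_{P_i})$. Let $\beta_i\colon\mathbb A\to\mathbb F_3$ be the linear map that vanishes on all components except $\mathbb A_{[m]\setminus\{i\}}$, and is given there by
$$\beta_i(a_{i_1,\delta_1}\cdots a_{i_{m-1},\delta_{m-1}})=\phi_{i_{m-1},i}\prod_{t=1}^{m-1}\eta(\delta_t)\chi_{i_t}.$$
It is $\Delta$-invariant, because $m-1$ is even.

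**Lemma 4.2.** *Let $\mathcal A$ be a colour class. Suppose that for one $x\in\mathcal A$ our coordinates define a term of the sum in Proposition 4.1 with assigned tuple $x$. Then they do so for all $x\in\mathcal A$. Moreover, the weight and $B_j(\phi)-\Xi(x)$ are constant on $\mathcal A$, where*
$$\Xi(x)=\sum_{i=1}^m\ \sum_{\delta\in\Delta_i\cap\{1,\sigma\}}\beta_i\big(\mu_x(y_{P_i,\delta})\big).$$

*Proof.* The data (C2) determine the action of $\Delta$ on characters, and all their localisations. They therefore determine whether $\chi$ defines a cubic field with $f=f_0P_1\cdots P_m$, and whether (T3) and (T4) hold. The other conditions for membership of $\mathcal T(X)$ depend only on the frame and on the restriction of $\chi$ above $3$.

For tame $w$ we have $g_w=y_w\tau_w^a$, with $a$ determined by (C2). Modulo $\lambda^{j+1}$, only the Fox terms with $\#I\le m-2$ matter. Such a term is part of the colour unless $g$ and $h$ have distinct indices $i,i'$ and $I=[m]\setminus\{i,i'\}$. In that case it is divisible by $\lambda^j$.

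Hence $N_x$ is constant modulo $\lambda^j$ on $\mathcal A$. So are $Z_j$, $V_j$ and the weight. The rule assigning the tuple depends only on the numbers $z_p,v_p$ and on the order of the large primes. These are fixed by the coordinates, the colour and the frame.

In the remaining Fox terms, only the words with exactly one letter of each index in $I$, and no base letter, survive modulo $\lambda^{j+1}$. We have $t_h\equiv\chi(h)\lambda\pmod{\lambda^2}$. By Lemma 3.3,
$$\chi(\tau_{P_i,\delta})=\eta(\delta)\chi_i,\qquad z(\tau_{P_i,\delta})=\eta(\delta)\chi_iz_{P_i}.$$
Choose lifts $\tilde z_l\in\Lambda$ with $N_x\tilde z_l\equiv0\pmod{\lambda^j}$, the same for all $x\in\mathcal A$. The remaining terms then contribute exactly $\Xi(x)$ to $B_j(\phi)=\sum_lv_l\cdot N_x\tilde z_l/\lambda^j$. ∎

### 4.3. Cubes and reciprocity

A *cube* $\mathbf c$ on a set $J\subset[m]$ is a choice of $P_i^0,P_i^1\in\mathcal P_i$ for each $i\in J$. It is *non-degenerate* if $P_i^0\ne P_i^1$ for all $i$. Let $\mu_{\mathbf c}=\mu_\kappa$ for $\kappa=\sum_{i\in J}(1_{P_i^0}-1_{P_i^1})$. By multilinearity, $\mu_{\mathbf c}(g)_I$ is the alternating sum of $\mu_x(g)_I$ over the coordinates in $I$, for every $I\subset J$.

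**Lemma 4.3.** *Let $\mathbf c$ be a non-degenerate cube on $J\ne[m]$. Suppose that the data (C1) involving only indices in $J$ are constant on its vertices. Then $\mu_{\mathbf c}$ induces a $\Delta$-equivariant homomorphism $\hat G\to\mathbb A^\times$.*

*Proof.* We have $\mu_{\mathbf c}(\mathcal B)=1$, so the relators above $3f_0$ are killed. So are the relators above primes outside the cube, since their inertia is killed.

Let $P\in\mathcal P_i$ belong to the cube. Every word in $\mu_{\mathbf c}(y_{P,\delta})-1$ contains a letter of index $i$. Hence $\mu_{\mathbf c}(y_{P,\delta})$ commutes with $1\pm a_{i,\delta}$, which has order $3$, and the relator is killed.

By Lemma 3.1(2), the map factors through $\hat G$. Equivariance holds on the $\tau_{P,\delta}$ by construction, and on the base generators because $\mu_{\mathbf c}(\mathcal B)=1$. ∎

Put $\bar a_i=\sum_{\delta\in\Delta_i}\eta(\delta)a_{i,\delta}$, and let
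$$Y^*=[\bar a_1,[\bar a_2,\dots,[\bar a_{m-2},\bar a_{m-1}]\dots]]\in\mathbb A_{[m-1]}.$$
This element is fixed by $\Delta$. We view linear forms on $\mathbb A_{[m-1]}$ as forms on $\mathbb A$, by projection.

**Lemma 4.4.** *In the situation of Lemma 4.2, there is a linear form $\ell$ on $\mathbb A_{[m-1]}$ with $\ell(Y^*)\ne0$ such that $\Xi$ and*
$$\Theta(x)=\ell(\mu_x(y_{P_m}))$$
*have the same alternating sum over every cube on $[m]$ with vertices in $\mathcal A$.*

*Proof.* We may assume that the cube $\mathbf c$ is non-degenerate. Let $Y_i$ be the component of $\mu_{\mathbf c}(y_{P_i^0})-\mu_{\mathbf c}(y_{P_i^1})$ in $\mathbb A_{[m]\setminus\{i\}}$. By Lemma 4.3 with $J=[m]\setminus\{i\}$, the same construction applied to the $\delta$-conjugates gives $\delta Y_i$. The alternating sum of $\Xi$ is therefore
$$\sum_i\tfrac12\#\Delta_i\cdot\beta_i(Y_i). \tag{4.2}$$

The elements of $\mathcal B$ map into the central subgroup $1+\mathbb A_{[m]}$, which has exponent $3$. So the relators above $3f_0$ map to $1$.

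For $P=P_i^\epsilon$, the element $\mu_{\mathbf c}(y_{P,\delta})$ is $1+Y$ plus words containing a letter of index $i$, where $Y\in\mathbb A_{[m]\setminus\{i\}}$. The corresponding relator maps to the central element $1+(-1)^\epsilon[Y,a_{i,\delta}]$. All other relators map to $1$. Thus, if $R$ is the kernel of $\Phi\to\hat G$, then $\mu_{\mathbf c}$ kills $R^3[R,\Phi]$.

The group $R/R^3[R,\Phi]$ is dual to $H^2(\hat G,\mathbb F_3)$, and the local invariants of a global class sum to zero. Hence a product $\prod_wr_w^{\pm1}$ lies in $R^3[R,\Phi]$. By our normalisation, the exponent at $(P,\delta)$ is $\omega(\delta)$. Applying $\mu_{\mathbf c}$ gives
$$\sum_i\sum_{\delta\in\Delta_i}\omega(\delta)[\delta Y_i,a_{i,\delta}]=0.$$

Put $\Omega_i=\sum_\delta\omega(\delta)(\delta Y_i)a_{i,\delta}$. The last identity says that $\Omega=\sum_i\Omega_i$ is invariant under cyclic rotation of words. Each word has exactly one rotation ending in a letter of index $m$, so $\Omega$ is the sum of the $m$ rotations of $\Omega_m$.

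Reading off the words ending in $a_{i,1}$ expresses each $Y_i$ as a fixed linear function of $Y_m$. Substituting in (4.2) defines $\ell$, with (4.2) equal to $\ell(Y_m)$. This is the alternating sum of $\Theta$.

It remains to evaluate $\ell$ at $Y_m=Y^*$. Then $\Omega_m=Y^*a'$, where $a'=\sum_\delta\omega(\delta)a_{m,\delta}$. For $i\ne m$, the letter of index $m$ in $Y_i$ is $a'$. Since $\sum_{\delta\in\Delta_m}\omega\eta(\delta)=0$, we get $\beta_i(Y_i)=0$. Finally,
$$\beta_m(Y^*)=(\phi_{m-1,m}-\phi_{m-2,m})\prod_{i<m}(\#\Delta_i\cdot\chi_i),$$
which is non-zero by (4.1). ∎

### 4.4. Cancellation

Let $\mathcal C$ be the set of non-degenerate cubes on $[m-1]$ for which $\mu_{\mathbf c}$ induces a $\Delta$-equivariant homomorphism on $\hat G$. These homomorphisms are unramified at $\mathcal P_m$. So neither they nor $\mathcal C$ depend on the places chosen above $\mathcal P_m$.

**Lemma 4.5.** *The places above $\mathcal P_m$ can be chosen so that every linear form $\ell$ on $\mathbb A_{[m-1]}$ with $\ell(Y^*)\ne0$ satisfies*
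$$\sum_{\mathbf c\in\mathcal C}\Big|\sum_{P\in\mathcal P_m}e\big(\ell(\mu_{\mathbf c}(y_P))\big)\Big|^2\ll e^{-2\xi}\prod_iU_i^2.$$

*Proof.* Write $s=s_m$, and let $o$ be its order. Independently for each $P\in\mathcal P_m$, conjugate the chosen place by a Haar-random element of the centraliser of $s$ in $\hat G\rtimes\Delta$, and renormalise $\tau_P$. The base generators remain valid.

Fix $\ell$ and $\mathbf c\in\mathcal C$. Let $\Gamma_0=\mu_{\mathbf c}(\hat G)$ and $\Gamma=\Gamma_0\rtimes\Delta$. Then $\Gamma$ is a Galois group over $\mathbb Q$ of bounded order, and the product of its ramified primes is $O(X^2)$.

Every element of $\Gamma$ above $s$ is conjugate to some $sy^{1/o}$ with $y\in C_{\Gamma_0}(s)$, and $y$ is unique up to conjugation by $C_\Gamma(s)$. Define a class function $\Psi$ by giving it, at this element, the average of $e\circ\ell$ over those conjugates of $y$. Put $\Psi=0$ on the elements not above $s$. The expectation of the summand at $P$ is then $\Psi(\mathrm{Frob}_P)$.

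The element $1+Y^*$ is an iterated commutator of the elements $1+\bar a_i\in\Gamma_0$, and it is central in $\Gamma$. For an irreducible $\rho$, the inner product of $\Psi$ and $\mathrm{tr}\,\rho$ is a multiple of
$$\sum_{y\in C_{\Gamma_0}(s)}e(\ell(y))\,\overline{\mathrm{tr}\,\rho(sy^{1/o})}.$$
Multiplying $y$ by $1+Y^*$ adds $\ell(Y^*)\ne0$ to $\ell(y)$. So the sum vanishes if $\rho(1+Y^*)=1$.

If $\rho(1+Y^*)\ne1$, then $\rho(1+\bar a_1)$ has order $3$, and conjugation by $\delta\in\Delta$ raises it to the power $\eta(\delta)$. Hence $\eta$ is trivial on $\Delta\cap\ker\rho$, which is a Sylow $2$-subgroup of $\ker\rho$. The field cut out by $\rho$ therefore contains $k$. As $d$ is good, $\rho$ is not exceptional.

It follows that $\sum_{P\in\mathcal P_m}\Psi(\mathrm{Frob}_P)\ll U_me^{-\xi}$. By independence, the mean square of the inner sum in the lemma is $O(U_m^2e^{-2\xi}+U_m)$. Sum over $\mathbf c$ and over the boundedly many $\ell$, and take a choice of places for which the total is at most its mean. ∎

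*Proof of Proposition 4.1.* For each frame, choose the places as in Lemma 4.5 before fixing lifts and coordinates. Let $\mathcal A$ be a colour class as in Lemma 4.2.

We extend functions by zero to $\prod_i\{1,\dots,U_i\}$, and use the box norm $\|\cdot\|$ there. The $2^m$-th power of $\|g\|$ is the average over all cubes of the product of the values of $g$ at the vertices, with the odd vertices conjugated. Repeated use of Cauchy–Schwarz gives
$$\Big|\mathbb E\,g\prod_ig_i\Big|\le\|g\| \tag{4.3}$$
whenever each $g_i$ is bounded by $1$ and independent of the $i$-th coordinate [Go].

By (4.3) and Lemma 4.4,
$$|\mathbb E\,1_{\mathcal A}e(\Xi)|\le\|1_{\mathcal A}e(\Xi)\|=\|1_{\mathcal A}e(\Theta)\|.$$
Let $\mathcal A'\subset\prod\mathcal P_i$ be defined by those entries of the colour that do not involve the index $m$. Then $1_{\mathcal A}$ is $1_{\mathcal A'}$ times a product of functions that each omit a coordinate.

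Expand $\|1_{\mathcal A}e(\Theta)\|^{2^m}$, fix one vertex of the cube, and apply (4.3) to the opposite vertex. This gives
$$\|1_{\mathcal A}e(\Theta)\|^{2^m}\le\|1_{\mathcal A'}e(\Theta)\|.$$

In the expansion of $\|1_{\mathcal A'}e(\Theta)\|^{2^m}$, the cubes that are degenerate in one of the first $m-1$ coordinates contribute $O(\exp(-\xi^5))$. For the other cubes, the first $m-1$ coordinates form an element of $\mathcal C$, by Lemma 4.3. Lemma 4.5 bounds their contribution by $O(e^{-2\xi})$.

By Lemma 4.2, each choice of coordinates and colour therefore contributes $O(e^{-2\xi/4^m}\prod U_i)$. There are $\exp(O(\xi^{1/2}))$ such choices, which gives the required bound for the frame. ∎

## 5. Proofs of the main theorems

Let $\pi_u(r,r')$ be the probability that a uniformly random pairing $\mathbb F_3^r\times\mathbb F_3^{r+u}\to\mathbb F_3$ has left kernel of dimension $r'$.

Expand the indicator function of this event in additive characters. Its constant coefficient is $\pi_u(r,r')$. Its coefficient at a tensor $\phi$ is bounded by $1$, and depends on $\phi$ only through its rank. So Proposition 4.1 applies to the non-constant terms.

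Fix $n\ge1$, take $M\ge2n+1$, and put $r_i(F)=\dim Z_{2i+1}$. Recall that $Z_{2i}=Z_{2i+1}$ for $i\ge1$. By induction, the number of $F\in\mathcal T(X)$ with given $(r_0,\dots,r_n)$ is
$$\#\{F\in\mathcal T(X):r_0(F)=r_0\}\prod_{i=1}^n\pi_u(r_{i-1},r_i)+O(Xe^{-c\xi}). \tag{5.1}$$
By (T1), only $\xi^{O(1)}$ sequences are relevant, so the total error is $o(X)$.

Let $C_r$ be the cokernel of a Haar-random map $\mathbb Z_3^{r+u}\to\mathbb Z_3^r$. Conditional on the map modulo $3$, row and column operations turn it into the direct sum of an identity matrix and $3$ times a smaller Haar-random matrix. Hence the product in (5.1) is the probability that $3^{i-1}C_{r_0}$ has $3$-rank $r_i$ for all $1\le i\le n$.

By [Wo2, Theorem 1.3], as $r\to\infty$ the law of $C_r$ converges to the probability measure
$$\mathbb P_u(A)=\frac{\prod_{i>u}(1-3^{-i})}{(\#A)^u\cdot\#\mathrm{Aut}\,A}$$
on finite abelian $3$-groups. By Lemma 3.3, we always have $r_0\ge M-3$. Recall also that $\mathcal T(X)$ and $\mathcal F(X)$ differ in a proportion $o(1)$ of their elements.

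*Proof of Theorem 1.1.* Take $u=0$. By Lemma 3.4, a typical field that fails Leopoldt's conjecture at $3$ has $r_n\ne0$. Let $X\to\infty$ and then $M\to\infty$ in (5.1). The upper density of the fields that fail the conjecture is then at most $\mathbb P_0(3^{n-1}A\ne0)$. This tends to $0$ as $n\to\infty$. ∎

*Proof of Theorem 1.2.* Take $u=2$, and choose $n$ with $3^{n-1}A=0$. By Lemma 3.4, a typical field satisfies $3\,\mathrm{Cl}_F[3^\infty]\cong A$ if and only if $r_i$ is the $3$-rank of $3^{i-1}A$ for $1\le i\le n$. Letting $X\to\infty$ and then $M\to\infty$ in (5.1) shows that the upper and lower densities of these fields both equal $\mathbb P_2(A)$. ∎
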